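\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Hh}{\mathfrak H}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\J}{\mathcal J}
\newcommand{\ii}{\mathrm i}
\newcommand{\qq}{\mathbf q}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Det}{\mathop{\rm Det}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\tp}[1]{{}^{t}\!#1}
\newcommand{\pf}{\noindent{\sl Proof.} }
\newcommand{\epf}{\hfill$\square$\vskip 6pt}

\begin{document}

\title{The Schottky Form in Every Genus and\\ Hyperdeterminantal Theta Identities}
\author{Claude}
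\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We extend the Schottky form of genus four to a vector-valued Siegel modular
form that vanishes on the Jacobians of every genus $g$. It is a theta series
of the lattice $E_8$, with a harmonic coefficient that does not depend on $g$.
Its vanishing is an identity of degree eight among derivatives of theta
functions at the origin, in which no point of the curve appears. We show that
$(g-2)(g-3)/2$ of its components cut out the Jacobian locus transversally at a
general point, and that their differentials form a basis of the quadrics
containing the general canonical curve. We also obtain a weak solution of the
Schottky problem by explicit scalar modular forms of weight $2g$. The vanishing
follows from an action of the Lie algebra $E_8$ and a computation with its
Casimir operator.
\end{abstract}

\section{Introduction}

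Let $C$ be a compact Riemann surface of genus $g\ge4$, marked by a symplectic
basis of $H_1(C,\ZZ)$, and let $\tau$ be its period matrix. The closure $\J_g$
of the set of such matrices has codimension $(g-2)(g-3)/2$ in the Siegel upper
half-space $\Hh_g$. For non-hyperelliptic $C$, its conormal space at $\tau$ is
the space of quadrics containing the canonical curve. Matone and Volpato
\cite{MV} wrote Petri's basis of these quadrics as determinantal theta
identities, which depend on points of $C$. They also singled out the problem of
finding the analogue in higher genus of the Schottky--Igusa form, the modular
form of weight $8$ that defines $\J_4$.

That form is proportional to the difference of the theta series of
$E_8\oplus E_8$ and $D_{16}^+$. The difference makes sense in every genus, but
it does not vanish on $\J_5$ \cite{GSM}. The form has a second expression, as a
theta series of $E_8$ with a harmonic coefficient \cite[\S5.4]{CL}. This too
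makes sense in every genus, and it is vector-valued for $g>4$. We prove that it
vanishes on $\J_g$ for all $g$, and that it has $\J_g$ as a generically reduced
component of its zero locus.

\subsection{Basic notation}

Let $\varepsilon_1,\ldots,\varepsilon_8$ be the standard basis of $\h:=\CC^8$
and $(\ ,\ )$ the standard bilinear form. We take the lattice $E_8$ to be
$$\Lambda:=\Bigl\{x\in\ZZ^8\cup(\ZZ+\tfrac12)^8\ \Big|\ \sum_rx_r\in2\ZZ\Bigr\}\ .$$
Its vectors of norm $2$ are the roots, and $W:={\rm Aut}(\Lambda)$ is the Weyl
group. A sum over $\alpha$ is always a sum over the $240$ roots, unless
otherwise indicated. The vectors
$\ell_k:=\varepsilon_{2k-1}+\ii\varepsilon_{2k}$, $1\le k\le4$, span an
isotropic subspace $L\subset\h$. Set
$$D(x_1,\ldots,x_4):=\Bigl(\det_{1\le j,k\le4}(\ell_k,x_j)\Bigr)^4\ ,
\qquad x_j\in\h\ .$$
For $v=(v_1,\ldots,v_g)\in\Lambda^g$, $z\in\CC^g$ and $\tau\in\Hh_g$, write
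$$vz:=\sum_iz_iv_i\in\h\ ,\qquad
\qq(v):=\exp\Bigl(\pi\ii\sum_{i,j}\tau_{ij}(v_i,v_j)\Bigr)\ .$$
The object of this paper is the series
\begin{equation}\label{defF}
F_g(\tau;a_1,\ldots,a_4):=\sum_{v\in\Lambda^g}D(va_1,\ldots,va_4)\,\qq(v)\ ,
\qquad a_1,\ldots,a_4\in\CC^g\ .
\end{equation}
We denote the standard basis of $\CC^g$ by $e_1,\ldots,e_g$.

For a characteristic $\delta=(\delta',\delta'')\in\{0,\frac12\}^{2g}$, let
$$\theta[\delta](z):=\sum_{n\in\ZZ^g+\delta'}
e^{\pi\ii\,\tp n\tau n+2\pi\ii\,\tp n(z+\delta'')}\ .$$
If $\delta$ is even, $R[\delta]$ denotes the symmetric quadrilinear form on
$\CC^g$ with components
$$R[\delta]_{ijkl}:=\theta\,\theta_{ijkl}-\theta_{ij}\theta_{kl}
-\theta_{ik}\theta_{jl}-\theta_{il}\theta_{jk}\ ,$$
where $\theta=\theta[\delta]$, the indices denote derivatives in $z$, and
everything is evaluated at $z=0$. If $\theta(0)\ne0$, this is
$\theta^2\,\partial_i\partial_j\partial_k\partial_l\log\theta$ at the origin.
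Cayley's combinatorial hyperdeterminant of a $4\times4\times4\times4$ array is
$$\Det(T_{ijkl}):=\sum_{r,s,t\in S_4}{\rm sgn}(rst)
\prod_{i=1}^4T_{i\,r(i)\,s(i)\,t(i)}\ .$$

\subsection{The strategy}

For any $\tau\in\Hh_g$, the theta function of $\Lambda$ is a $W$-invariant
function on $\h\otimes\CC^g$, and $F_g$ is a part of its Taylor expansion in
degree $16$. When $\tau$ comes from a curve, the symmetry is larger. The Taylor
coefficients then define a linear functional on the basic representation of the
affine Lie algebra of type $E_8$. By the residue theorem, this functional is
invariant under the simple Lie algebra $\g$ of type $E_8$. Hence $F_g(\tau)$
depends only on the average of $D$ over the compact group $E_8$.

The main step is to show that this average $f$ is zero, although the average of
$D$ over $W$ is not. As a function of its first argument, $f$ lies in
$\Sym^4\g$. Since $\h$ is abelian, one can compute the mean value on $f$ of the
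Casimir operator of this factor, and it equals $144$. The irreducible
representations with a smaller Casimir eigenvalue are exactly those occurring in
$\g\otimes\g$, and we exclude them by a reduction to $\mathfrak{sl}_2$. Thus only
the representation with eigenvalue $144$ can occur. This representation has no
vector fixed by $E_7$, and that forces $f=0$.

To see that we have found enough equations, we expand $F_g$ near a rational curve
with $g$ nodes. There the Jacobian matrix of suitable components becomes
diagonal.

\subsection{Main results}

The first result is Schottky's relation in arbitrary genus.

\begin{theorem}\label{main}
Let $\tau$ be the period matrix of a compact Riemann surface of genus $g\ge4$.
Then $F_g(\tau;a_1,\ldots,a_4)=0$ for all $a_1,\ldots,a_4\in\CC^g$.
Equivalently,
\begin{equation}\label{identity}
\sum_{\delta\ {\rm even}}
\Det\bigl(R[\delta](a_i,a_j,a_k,a_l)\bigr)_{1\le i,j,k,l\le4}=0\ .
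\end{equation}
\end{theorem}

The second result says that this relation defines the Jacobian locus up to other
components, and that it gives the quadrics through the canonical curve as theta
series.

\begin{theorem}\label{schottky}
Let $g\ge4$.
\begin{itemize}
\item[i.] $F_g$ is a non-zero Siegel modular form for ${\rm Sp}(2g,\ZZ)$, with
values in the representation of ${\rm GL}_g$ of highest weight
$(8,8,8,8,4,\ldots,4)$. The Siegel operator maps $F_{g+1}$ to $F_g$, and $F_4$
is a non-zero multiple of the Schottky--Igusa form.
\item[ii.] The $(g-2)(g-3)/2$ functions
$$F_{kl}(\tau):=F_g(\tau;e_1,e_2,e_k,e_l)\ ,\qquad3\le k<l\le g\ ,$$
have linearly independent differentials at the period matrix of a general marked
curve. Hence $\J_g$ is a generically reduced irreducible component of their
common zero locus, and also of the zero locus of $F_g$.
\item[iii.] In the coordinates $X_1,\ldots,X_g$ given by the normalized abelian
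differentials, the quadrics
$$Q_{kl}(X):=\sum_{v\in\Lambda^g}D(v_1,v_2,v_k,v_l)\,(vX,vX)\,\qq(v)\ ,
\qquad3\le k<l\le g\ ,$$
contain the canonical image of $C$. For a general marked curve they are a basis
of the quadrics containing it, and for $g\ge5$ they generate its ideal.
\end{itemize}
\end{theorem}

One can also pass to scalar modular forms. Let $\gamma_j\in\CC^g$ be the gradient
at $z=0$ of the theta function with odd characteristic $(e_j/2,e_j/2)$, and set
$\ell_k(v):=\tp{\bigl((\ell_k,v_1),\ldots,(\ell_k,v_g)\bigr)}$.

\begin{theorem}\label{scalar}
For $3\le k<l\le g$, the series
$$S_{kl}(\tau):=\sum_{v\in\Lambda^g}
\det\bigl(\ell_1(v),\ldots,\ell_4(v),\gamma_3,\ldots,\check\gamma_k,\ldots,
\check\gamma_l,\ldots,\gamma_g\bigr)^4\,\qq(v)\ ,$$
where the two checked columns are omitted, is a Siegel modular form of weight
$2g$ for the principal congruence subgroup $\Gamma_g(2)$. These forms vanish on
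$\J_g$, and $\J_g$ is a generically reduced irreducible component of their common
zero locus.
\end{theorem}

Let us compare these statements with earlier work. Schottky \cite{Schottky} found
his form in 1888, and Igusa \cite{Igusa} and Freitag \cite{Freitag} proved that
it defines $\J_4$. Van Geemen \cite{vG} and Donagi \cite{Donagi} showed that
$\J_g$ is a component of the Schottky--Jung loci. Farkas, Grushevsky and Salvati
Manni \cite{FGSM} then gave an explicit weak solution of the Schottky problem in
every genus. Their equations are polynomials of degree $2^{3\cdot2^{g-4}+1}$ in
the theta constants, and so have weight $2^{3\cdot2^{g-4}}$. Ours involve
derivatives of theta functions. In exchange, \eqref{identity} has degree $8$ for
all $g$, and the scalar forms have weight $2g$. Forms that are compatible under
the Siegel operator and vanish on every $\J_g$ are called stable Schottky forms.
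Codogni and Shepherd-Barron \cite{CSB} state that there are none in the scalar
case, while Codogni \cite{Codogni} found stable equations for the hyperelliptic
locus. The sequence $(F_g)$ is a vector-valued stable Schottky form (see Remark
\ref{remstable}).

Complete characterizations of Jacobians are known in terms of the KP equation
\cite{ADC,Shiota} and of trisecants \cite{Krichever}. A proof of the
$\Gamma_{00}$ conjecture has recently been given by Grushevsky and Shatsila
\cite{GS}. These criteria involve auxiliary vectors or points, which must be
eliminated to obtain equations in $\tau$. For other relations between vertex
algebras and the Schottky problem, see \cite{CC}. Our solution is a weak one: for
$g\ge5$ the zero locus of $F_g$ has other components (Remark \ref{remweak}).

\section{Lemmas on the invariants of $E_8$}\label{secinv}

This section is purely algebraic. We first study the average of $D$ over the Weyl
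group. We then prove, in Proposition \ref{key}, that its average over the compact
Lie group is zero.

\subsection{Harmonic invariants of the Weyl group}

Let $H$ be the space of harmonic quartic polynomials on $\h$, and let
$Z_\alpha\in H$ be the harmonic part of $(\alpha,x)^4$. The basic invariants of
$W$ have degrees $2,8,12,\ldots$ The group $W$ is transitive on the roots, and the
stabilizer $W_\alpha$ of $\alpha$ is the Weyl group of type $E_7$, whose basic
invariants on $\alpha^\perp$ have degrees $2,6,8,\ldots$ So the
$W_\alpha$-invariant quartics are spanned by $(\alpha,x)^4$, $(\alpha,x)^2(x,x)$
and $(x,x)^2$, and
\begin{equation}\label{zonal}
H^{W_\alpha}=\CC Z_\alpha\ .
\end{equation}
Dually, every $W_\alpha$-invariant linear form on $H$ is a multiple of the
evaluation at $\alpha$.

\begin{lem}\label{lemH}
Every $W$-equivariant linear map $H\to\h\otimes\h$ is zero. In particular,
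\begin{equation}\label{design}
\sum_\alpha p(\alpha)\,\alpha\otimes\alpha=0\qquad\hbox{for all }p\in H\ .
\end{equation}
Moreover, a quartic form on $\h$ that vanishes at all the roots is harmonic.
\end{lem}

\pf A map $H\to\wedge^2\h$ gives an invariant differential $2$-form with quartic
coefficients. By Solomon's theorem \cite{Solomon}, the invariant $2$-forms are
generated over the invariants by the products $dp_i\wedge dp_j$ of differentials
of basic invariants. Their coefficients have degree at least $1+7$, so the map is
zero.

A map $H\to\Sym^2\h$ gives an invariant polynomial $b(x,y)$ that is a harmonic
quartic in $x$ and is quadratic in $y$. By \eqref{zonal},
$b(x,\alpha)=cZ_\alpha(x)$, with $c$ independent of $\alpha$. The sum of
$\alpha\otimes\alpha$ is the same over the two sets
$$\Sigma:=\{\varepsilon_1\pm\varepsilon_2,\ \varepsilon_3\pm\varepsilon_4\}\ ,\qquad
\Sigma':=\{\varepsilon_1\pm\varepsilon_3,\ \varepsilon_2\pm\varepsilon_4\}\ ,$$
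and hence so is the sum of $b(x,\alpha)$. On the other hand,
$$\sum_{\alpha\in\Sigma}(\alpha,x)^4-\sum_{\alpha\in\Sigma'}(\alpha,x)^4
=12(x_1^2-x_4^2)(x_2^2-x_3^2)$$
is harmonic and non-zero. Thus $c=0$. Since the tensors $\alpha\otimes\alpha$ span
$\Sym^2\h$, we get $b=0$.

Finally, write a quartic as $p+(x,x)r$, with $p\in H$ and $r$ quadratic. If it
vanishes at the roots, then \eqref{design} gives
$\sum_\alpha r(\alpha)\,\alpha\otimes\alpha=0$. Pairing with the complex conjugate
of $r$ yields $\sum_\alpha|r(\alpha)|^2=0$, so that $r=0$. \epf

\begin{lem}\label{lemD4}
The sum of $D(v_1,\ldots,v_4)$, over all quadruples in $\Lambda$ whose Gram matrix
is the Cartan matrix of type $D_4$, is not zero.
\end{lem}

\pf Define $J$ by $J\varepsilon_{2k-1}=\varepsilon_{2k}$ and
$J\varepsilon_{2k}=-\varepsilon_{2k-1}$. It preserves $\Lambda$ and makes it a free
$\ZZ[\ii]$-module of rank $4$. The map $x\mapsto((\ell_k,x))_k$ from $\RR^8$ to
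$\CC^4$ takes $J$ to multiplication by $\ii$, and pulls the standard Hermitian
product back to $(x,y)+\ii(x,Jy)$. Let $d$ be the determinant of the image of a
$\ZZ[\ii]$-basis of $\Lambda$. Then $|d|=1$, because $\Lambda$ is unimodular, and
$$\det(\ell_k,v_j)=d\,n(v)\ ,\qquad n(v)\in\ZZ[\ii]\ .$$

For a quadruple as in the statement, there are orthonormal vectors
$u_1,\ldots,u_4\in\RR^8$ such that the lattice spanned by the $v_j$ is the one
spanned by the $u_r\pm u_s$. Let $b$ be the skew matrix $b_{rs}:=(u_r,Ju_s)$. Then
$$|n(v)|^2=4\det(1+\ii b)=4\Bigl(1-\sum_{r<s}b_{rs}^2+{\rm Pf}(b)^2\Bigr)\ .$$
The numbers $(u_r+u_s,J(u_r-u_s))$ and $(u_r-u_s,J(u_s-u_t))$ are integers. Hence
$$2b_{rs}\in\ZZ\ ,\qquad b_{rs}+b_{st}+b_{tr}\in\ZZ\ .$$
If some $|b_{rs}|=1$, then $Ju_s=\pm u_r$ and $n(v)=0$. Otherwise all the $b_{rs}$
lie in $\{0,\pm\frac12\}$, and the graph of the non-zero entries has an even number
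of edges in each triangle. Such a graph on four vertices is empty, a star with
three edges, or a $4$-cycle. Accordingly, $|n(v)|^2$ equals $4$, $1$, or
$4\,{\rm Pf}(b)^2\in\{0,1\}$. In every case $n(v)^4\in\{0,1,16\}$. So all the terms
are non-negative multiples of $d^4$, and the choice $u_r=\varepsilon_{2r-1}$ gives
a non-zero one. \epf

We say that a polynomial in four vector variables $x=(x_1,\ldots,x_4)$ has
{\it type} $\det^4$ if the substitution $x\mapsto xu$ multiplies it by
$(\det u)^4$, for all $u\in{\rm GL}_4$. The polynomial $D$ has this type, and it
is harmonic in each variable because $L$ is isotropic. The same is true of
$$P:=\frac1{|W|}\sum_{w\in W}wD\ .$$
The next lemma is the triality argument of \cite[\S5.4]{CL}.

\begin{lem}\label{lemunique}
$P$ is non-zero at some quadruple of roots. Every $W$-invariant polynomial on
$\h^4$ that has type $\det^4$ and is harmonic in $x_1$ is a multiple of $P$.
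\end{lem}

\pf The set of quadruples in Lemma \ref{lemD4} is $W$-stable, so $P$ and $D$ have
the same sum over it. This proves the first assertion.

A polynomial of type $\det^4$ that is harmonic in $x_1$ is killed by all the mixed
Laplacians, since these are spanned by the ${\rm GL}_4$-conjugates of the Laplacian
in $x_1$. By \cite{KV}, such polynomials form an irreducible representation of
${\rm O}_8$. Its restriction to ${\rm SO}_8$ is the sum of the two representations
of highest weights $(4,4,4,\pm4)$, which are exchanged by any reflection. These are
the spaces of harmonic polynomials of degree $8$ on the two half-spin
representations. It is therefore enough to show that one of them has a
one-dimensional space of invariants under $W^+:=W\cap{\rm SO}_8$.

After rescaling, identify $\Lambda$ with the ring of integral octonions, so that
the roots become the units \cite{CS}. The group ${\rm Spin}_8$ consists of the
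triples $(A_1,A_2,A_3)\in{\rm SO}_8^3$ with $A_1(xy)=A_2(x)A_3(y)$. The three
projections are the vector and the two half-spin representations. The group $W^+$
is generated by the maps $x\mapsto uxu$, with $u$ a unit. By the Moufang identity
$u(xy)u=(ux)(yu)$, such a map lifts to a triple in which $A_2$ is left
multiplication by $u$, and this preserves $\Lambda$. So the second projection maps
the inverse image of $W^+$, which has order $2|W^+|$, into $W^+$. Its kernel has
order at most $2$, so the image is all of $W^+$. Finally, $W^+$ has exactly one
invariant harmonic polynomial of degree $8$ up to a factor, because the degrees of
$W$ are $2,8,12,\ldots$ and the anti-invariants begin in degree $120$. \epf

\subsection{The average over the compact group}

Let $\g$ be the complex simple Lie algebra of type $E_8$ with Cartan subalgebra
$\h$. Extend $(\ ,\ )$ to an invariant form on $\g$, and choose root vectors
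$X_\alpha$ with $(X_\alpha,X_{-\alpha})=1$. We use the form to identify $\g$ with
its dual. Then
$$\mathcal S:=(\Sym^4\g)^{\otimes4}\subset\Sym^{16}(\g\otimes\CC^4)$$
is the space of polynomials on $\g^4$ that are homogeneous of degree $4$ in each
variable. It contains $(\Sym^4\h)^{\otimes4}$, and hence $D$ and $P$.

Let $K$ be the compact form of the group, chosen so that its Lie algebra contains
$\ii\RR^8$. A $K$-invariant Hermitian product on $\g$ induces a
$K\times{\rm U}(4)$-invariant Hermitian product $\langle\ ,\ \rangle$ on
$\Sym^{16}(\g\otimes\CC^4)$. For this product, restriction to $\h^4$ is an
orthogonal projection. Denote by $\Pi$ the average over $K$, in any
finite-dimensional representation, and set
$$f:=\Pi D=\Pi P\ .$$
Then $f$ has type $\det^4$, and $\langle D,f\rangle=\|f\|^2$.

Let $\{Y_m\}$ and $\{Y^m\}$ be dual bases of $\g$. The Casimir operator
$\Omega:=\sum_mY_mY^m$ acts on the irreducible module $V(\lambda)$ by
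$c(\lambda):=(\lambda,\lambda+2\rho)$, and in particular on $\g$ by $60$. Let
$\Omega_1$ be its action on the first tensor factor of $\mathcal S$.

\begin{lem}\label{lem144}
$\langle\Omega_1f,f\rangle=144\,\|f\|^2$.
\end{lem}

\pf For $4\times4$ matrices $A,B$, define an operator $t(A,B)$ on
$\Sym^{16}(\g\otimes\CC^4)$ by
\begin{multline*}
t(A,B)\prod_{r=1}^{16}(y_r\otimes u_r):=\\
\sum_{r\ne s}\sum_m\bigl([Y_m,y_r]\otimes Au_r\bigr)
\bigl([Y^m,y_s]\otimes Bu_s\bigr)\prod_{n\ne r,s}(y_n\otimes u_n)\ ,
\end{multline*}
the sum being over ordered pairs. If $E_{ij}$ are the matrix units, then on
$\mathcal S$
\begin{equation}\label{casimirs}
\Omega=16\cdot60+t(1,1)\ ,\qquad\Omega_1=4\cdot60+t(E_{11},E_{11})\ .
\end{equation}
The group ${\rm U}(4)$ acts on $D$ and on $f$ by the same character. So the
bilinear form $\langle t(A,B)D,f\rangle$ is invariant under simultaneous
conjugation of $A$ and $B$, and there are constants $a,b$ with
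$$\langle t(A,B)D,f\rangle=a\,\tr A\,\tr B+b\,\tr(AB)\ .$$
For $h,h'\in\h$, the tensor
$$\sum_m[Y_m,h]\otimes[Y^m,h']
=-\sum_\alpha(\alpha,h)(\alpha,h')\,X_\alpha\otimes X_{-\alpha}$$
is symmetric. Hence $t(E_{11},E_{22})$ and $t(E_{21},E_{12})$ agree on
$\Sym^{16}(\h\otimes\CC^4)$, which contains $D$. This gives $a=b$.

Since $f$ is invariant, $\langle\Omega D,f\rangle=0$. By \eqref{casimirs} this reads
$960\|f\|^2+16a+4b=0$, so that $a=b=-48\|f\|^2$. As $\Omega_1$ commutes with $K$,
$$\langle\Omega_1f,f\rangle=\langle\Omega_1D,f\rangle
=240\|f\|^2+a+b=144\|f\|^2\ .$$
\epf

\begin{lem}\label{lemsmall}
If $\kappa:\Sym^4\g\to\g\otimes\g$ is $\g$-equivariant, then $(\kappa\otimes1)f=0$,
where $\kappa$ acts on the first factor of $\mathcal S$.
\end{lem}

\pf The subspace $H\subset\Sym^4\h$ has weight zero. So for $p\in H$ we can write
$$\kappa(p)=\kappa_0(p)+\sum_\alpha\kappa_\alpha(p)\,X_\alpha\otimes X_{-\alpha}\ ,
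\qquad\kappa_0(p)\in\h\otimes\h\ .$$
A lift of $w\in W$ to $K$ sends $X_\alpha\otimes X_{-\alpha}$ to
$X_{w\alpha}\otimes X_{-w\alpha}$. Therefore $\kappa_0$ is $W$-equivariant and
$\kappa_{w\alpha}(wp)=\kappa_\alpha(p)$. Lemma \ref{lemH} gives $\kappa_0=0$, and
\eqref{zonal} gives $\kappa_\alpha(p)=c\,p(\alpha)$ for a constant $c$. Since $P$ is
harmonic in its first variable,
$$(\kappa\otimes1)P=c\sum_\alpha X_\alpha\otimes X_{-\alpha}\otimes P_\alpha\ ,
\qquad P_\alpha:=P(\alpha,x_2,x_3,x_4)\ .$$

Because $P$ has type $\det^4$, the polynomial $P_\alpha$ does not change when
multiples of $\alpha$ are added to $x_2,x_3,x_4$. Thus
$P_\alpha\in(\Sym^4\alpha^\perp)^{\otimes3}$, where $\alpha^\perp\subset\h$. In
particular $P_\alpha$ is fixed by the subgroup ${\rm SU}(2)\subset K$ attached to
$\alpha$. The average of an element of $\mathfrak{sl}_2\otimes\mathfrak{sl}_2$ over
this subgroup is determined by its contraction with the invariant form. So
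$X_\alpha\otimes X_{-\alpha}$ and $\frac12\alpha\otimes\alpha$ have the same average.
It follows that
$$(\kappa\otimes1)f=\Pi(\kappa\otimes1)P
=\frac c2\,\Pi\Bigl(\sum_\alpha\alpha\otimes\alpha\otimes P_\alpha\Bigr)\ ,$$
and the last sum vanishes by \eqref{design}. \epf

We number the simple roots $\alpha_i$ and the fundamental weights $\varpi_i$ as in
\cite{Bourbaki}. The centralizer in $\g$ of the $\mathfrak{sl}_2$ attached to a root
is a subalgebra $\mathfrak e_7$, and all these subalgebras are conjugate. The
following fact can be read from branching tables. We include a proof by the usual
argument for symmetric pairs.

\begin{lem}\label{lemE7}
$V(\varpi_2)$ has no non-zero vector fixed by $\mathfrak e_7$.
\end{lem}

\pf Let $\mathfrak m\cong\mathfrak{so}_8$ be the subalgebra with simple roots
$\alpha_2,\ldots,\alpha_5$, and let
$\mathfrak p=\mathfrak m\oplus\mathfrak a\oplus\mathfrak n$ be the corresponding
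standard parabolic subalgebra. The roots orthogonal to those of $\mathfrak m$ define
a second subalgebra $\mathfrak m'\cong\mathfrak{so}_8$. It commutes with
$\mathfrak m$ and has Cartan subalgebra $\mathfrak a$.

Let $\alpha$ be a root of $\mathfrak m'$. The involution
$\sigma:=\exp(\pi\ii\,{\rm ad}\,\alpha)$ has fixed algebra
$\mathfrak k=\mathfrak{sl}_2\oplus\mathfrak e_7$, and
$\mathfrak m\subset\mathfrak e_7$. Its fixed algebra in $\mathfrak m'$ is
$\mathfrak{so}_4\oplus\mathfrak{so}_4$, so $\sigma$ acts by $-1$ on some Cartan
subalgebra of $\mathfrak m'$. Conjugating $\sigma$ by an element of the group of
$\mathfrak m'$, we may assume that $\sigma=-1$ on $\mathfrak a$. We still have
$\mathfrak m\subset\mathfrak e_7$. Now $\sigma$ exchanges $\mathfrak n$ with the
opposite nilradical, so that $\g=\mathfrak k+\mathfrak p$.

Consequently $V:=V(\varpi_2)$ is generated as a $\mathfrak k$-module by
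$V^{\mathfrak n}$. The projection $V\to V^{\mathfrak e_7}$ commutes with
$\mathfrak k$. It vanishes on $V^{\mathfrak n}$, which is a non-trivial irreducible
$\mathfrak m$-module because $\alpha_2$ is a root of $\mathfrak m$. Hence the
projection is zero. \epf

\begin{prop}\label{key}
$\Pi D=0$. Equivalently, every $\g$-invariant linear form on $\mathcal S$ vanishes
on $D$.
\end{prop}

\pf The values of $c(\lambda)$ at $\varpi_1,\ldots,\varpi_8$ are
$$96,\quad144,\quad196,\quad300,\quad240,\quad180,\quad120,\quad60\ .$$
Also $c(2\varpi_8)=124$, and $c(\lambda+\mu)\ge c(\lambda)+c(\mu)$ for dominant
weights. So $c(\lambda)=144$ only for $\lambda=\varpi_2$, and $c(\lambda)<144$ only
for the five weights that appear in the standard decomposition
$$\g\otimes\g=V(0)\oplus V(\varpi_8)\oplus V(\varpi_1)\oplus V(\varpi_7)
\oplus V(2\varpi_8)\ ,$$
whose summands have dimensions $1$, $248$, $3875$, $30380$ and $27000$.

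Write $f=\sum_\lambda f_\lambda$, according to the isotypic decomposition of the
first factor of $\mathcal S$. The sum is orthogonal, and Lemma \ref{lem144} says that
$$\sum_\lambda\bigl(c(\lambda)-144\bigr)\|f_\lambda\|^2=0\ .$$
By Lemma \ref{lemsmall}, $f_\lambda=0$ whenever $c(\lambda)<144$. Hence
$f=f_{\varpi_2}$.

Evaluation at a root $\alpha$ is a linear form on $\Sym^4\g$ that is invariant under
the corresponding $\mathfrak e_7$. By Lemma \ref{lemE7} it vanishes on the isotypic
component of $V(\varpi_2)$. Thus
$$f(\alpha,x_2,x_3,x_4)=0\qquad\hbox{for every root }\alpha\ .$$
Let $f^\circ$ be the restriction of $f$ to $\h^4$. It is $W$-invariant, it has type
$\det^4$, and by Lemma \ref{lemH} it is harmonic in $x_1$. By Lemma \ref{lemunique} it
is a multiple of $P$. But $f^\circ$ vanishes at every quadruple of roots and $P$ does
not, so $f^\circ=0$. Finally
$\|f\|^2=\langle D,f\rangle=\langle D,f^\circ\rangle=0$. \epf

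\begin{remark}
The proposition implies that $P$ is not the restriction of an invariant polynomial on
$\g^4$. For two variables, by contrast, every Weyl group invariant is such a
restriction \cite{Joseph}. For us the proposition is a tool, and we claim no priority
for this consequence.
\end{remark}

\section{The $E_8$ symmetry of the theta function of a curve}\label{seccurve}

In this section we attach to a curve a $\g$-invariant linear form on the basic
representation. This is the conformal block of the lattice $E_8$. The construction
is the familiar one that makes the theta function of a Jacobian into a tau function
(see \cite{SW,KNTY}). We verify the invariance directly, so that no general theory of
conformal blocks is needed.

\subsection{The basic representation}

Let $\mathcal F$ be the symmetric algebra on $\bigoplus_{n\ge1}\h(-n)$, a sum of
copies of $\h$, and set
$\mathcal V:=\bigoplus_{\lambda\in\Lambda}\mathcal Fe^\lambda$. By the theorem of
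Frenkel and Kac \cite{FK}, the affine Lie algebra of $\g$ acts on $\mathcal V$. We
need the following properties of the operators $x(n)$, $x\in\g$, $n\in\ZZ$.

\begin{itemize}
\item[\it i.] $[x(0),y(n)]=[x,y](n)$, and $x(0)$ kills the vector
$\mathbf1:=e^0$.
\item[\it ii.] For $h\in\h$ and $n\ge1$, the operator $h(-n)$ is multiplication, and
$h(n)$ is the derivation of $\mathcal F$ sending $h'(-m)$ to $n\delta_{mn}(h,h')$. The
operator $h(0)$ acts on $\mathcal Fe^\lambda$ by $(h,\lambda)$.
\item[\it iii.] For $u\in\mathcal F$, the vector $X_\alpha(0)\,ue^\lambda$ is, up to a
non-zero factor depending only on $\alpha$ and $\lambda$, the coefficient of $z^{-1}$
in
$$\Gamma_\alpha(z)\,ue^\lambda:=z^{(\alpha,\lambda)}
\exp\Bigl(\sum_{n\ge1}\frac{z^n}n\alpha(-n)\Bigr)
\exp\Bigl(-\sum_{n\ge1}\frac{z^{-n}}n\alpha(n)\Bigr)u\,e^{\lambda+\alpha}\ .$$
\end{itemize}

We regard $\mathcal V$ as a $\g$-module through the operators $x(0)$.

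\subsection{The invariant linear form}

Let $\{A_j,B_j\}$ be the marking of $C$ and let
$\omega=\tp{(\omega_1,\ldots,\omega_g)}$ be the normalized abelian differentials. Fix
$p\in C$ and a local coordinate $z$ centered at $p$. Let $E(x,x')$ be the prime form
and $\mathcal B:=d_xd_{x'}\log E$ the fundamental bidifferential \cite{Fay}. Near $p$,
write
$$\omega=\sum_{n\ge1}U_nz^{n-1}dz\ ,\qquad
\mathcal B=\Bigl(\frac1{(z-w)^2}+\sum_{m,n\ge1}b_{mn}z^{m-1}w^{n-1}\Bigr)dz\,dw\ ,$$
with $U_n\in\CC^g$ and $b_{mn}=b_{nm}$. The vectors $U_n$ span $\CC^g$, since a
non-zero differential cannot vanish to infinite order. Set $\phi(x):=\int_p^x\omega$.

The periods of $\mathcal B(\cdot,x')$ along $A_j$ and $B_j$ are $0$ and
$2\pi\ii\,\omega_j(x')$. So the coefficient of $w^{n-1}dw$ in $\mathcal B(x,w)$ has a
multivalued primitive $I_n(x)$, holomorphic away from $p$, with periods $0$ and
$2\pi\ii(U_n)_j$, and with expansion
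\begin{equation}\label{In}
I_n=-z^{-n}+\sum_{m\ge1}b_{mn}\frac{z^m}m\ .
\end{equation}
Next, $E(x,p)^{-2}$ is a multivalued differential in $x$, holomorphic away from $p$.
It is unchanged along $A_j$, and along $B_j$ it is multiplied by
$\exp(2\pi\ii\tau_{jj}+4\pi\ii\phi_j(x))$. In the local coordinate,
\begin{equation}\label{prime}
E(x,p)^{-2}=z^{-2}\exp\Bigl(\sum_{m,n\ge1}b_{mn}\frac{z^{m+n}}{mn}\Bigr)dz\ .
\end{equation}
Indeed, $\log(E(z,w)/(w-z))$ is symmetric, vanishes for $z=w$, and has mixed
derivative $\sum b_{mn}z^{m-1}w^{n-1}$. These conditions determine it, and give
\eqref{prime} at $w=0$.

For $y=(y_1,\ldots,y_g)\in\h^g=\h\otimes\CC^g$, set
$$\Theta(y):=\sum_{v\in\Lambda^g}\qq(v)\exp\Bigl(2\pi\ii\sum_i(v_i,y_i)\Bigr)\ .$$
Define a linear form $\psi$ on $\mathcal V$ as follows. It is zero on
$\mathcal Fe^\lambda$ for $\lambda\ne0$. On $\mathcal F$ it is given by the generating
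function
\begin{equation}\label{psi}
\psi\Bigl(\exp\sum_nh_n(-n)\Bigr)
:=\exp\Bigl(\frac12\sum_{m,n}b_{mn}(h_m,h_n)\Bigr)\,
\Theta\Bigl(\sum_nh_n\otimes U_n\Bigr)\ ,
\end{equation}
read as an identity of power series in finitely many $h_n\in\h$.

\begin{prop}\label{invariant}
$\psi(x(0)\xi)=0$ for all $x\in\g$ and $\xi\in\mathcal V$.
\end{prop}

\pf This is clear for $x\in\h$. For $x=X_\alpha$ we need only consider
$\xi\in\mathcal Fe^{-\alpha}$. Put $u:=\exp\sum_nh_n(-n)$ and
$y:=\sum_nh_n\otimes U_n$. The second exponential in $\Gamma_\alpha(z)$ multiplies $u$
by $\exp(-\sum_n(\alpha,h_n)z^{-n})$. The first replaces $h_n$ by
$h_n+\alpha z^n/n$. By \eqref{In}, \eqref{prime} and \eqref{psi},
$$\psi\bigl(\Gamma_\alpha(z)\,ue^{-\alpha}\bigr)\,dz
=\exp\Bigl(\frac12\sum_{m,n}b_{mn}(h_m,h_n)\Bigr)\,\eta\ ,$$
where $\eta$ is the expansion at $p$ of
$$\eta(x):=\Theta\bigl(y+\alpha\otimes\phi(x)\bigr)\cdot E(x,p)^{-2}\cdot
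\exp\sum_n(\alpha,h_n)I_n(x)\ .$$

The three factors are unchanged along $A_j$. Since $(\alpha,\alpha)=2$, along $B_j$
they are multiplied respectively by
$$e^{-2\pi\ii\tau_{jj}-4\pi\ii\phi_j(x)-2\pi\ii(\alpha,y_j)}\ ,\qquad
e^{2\pi\ii\tau_{jj}+4\pi\ii\phi_j(x)}\ ,\qquad e^{2\pi\ii(\alpha,y_j)}\ .$$
So $\eta$ is single-valued. Each of its Taylor coefficients in the $h_n$ is a
meromorphic differential on $C$ with no pole other than $p$. Its residue at $p$ is
therefore zero. The Taylor coefficients of $u$ span $\mathcal F$, and the proposition
follows. \epf

\section{Hyperdeterminantal $\theta$ identities and the Jacobian locus}\label{sectheta}

Here we establish the modular properties of $F_g$ and express it through theta
functions with characteristics. We then compute its leading term at a rational nodal
curve. The last subsection combines these facts with Propositions \ref{key} and
\ref{invariant}.

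\subsection{Modularity and the expression by hyperdeterminants}

In this subsection $\tau\in\Hh_g$ is arbitrary. For $h_1,\ldots,h_4\in\h$, the
coefficient of $\prod_j(s_j^4/4!)$ in $\Theta(\sum_js_jh_j\otimes a_j)$ is
\begin{equation}\label{taylor}
(2\pi)^{16}\sum_{v\in\Lambda^g}\prod_{j=1}^4(h_j,va_j)^4\,\qq(v)\ .
\end{equation}
Since $D\in(\Sym^4L)^{\otimes4}$, the series $F_g$ is a linear combination of such
coefficients with all $h_j\in L$.

\begin{prop}\label{modular}
Let $M=\bigl(\begin{smallmatrix}\mathsf A&\mathsf B\\ \mathsf C&\mathsf D
\end{smallmatrix}\bigr)\in{\rm Sp}(2g,\ZZ)$ and $N:=\mathsf C\tau+\mathsf D$. Then
\begin{equation}\label{trans}
F_g(M\tau;\tp N^{-1}a_1,\ldots,\tp N^{-1}a_4)=(\det N)^4F_g(\tau;a_1,\ldots,a_4)\ .
\end{equation}
Furthermore, let $\tau'\in\Hh_1$, let $a_j\in\CC^{g+1}$, and let $a_j'$ consist of the
first $g$ coordinates of $a_j$. Then
\begin{equation}\label{product}
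F_{g+1}(\tau\oplus\tau';a_1,\ldots,a_4)=E_4(\tau')\,F_g(\tau;a_1',\ldots,a_4')\ ,
\end{equation}
where $E_4$ is the normalized Eisenstein series of weight $4$.
\end{prop}

\pf The lattice $\Lambda$ is even and unimodular of rank $8$. So the substitution
$(y,\tau)\mapsto((1\otimes\tp N^{-1})y,M\tau)$ multiplies $\Theta$ by $(\det N)^4$
and by the exponential of a linear combination of the products $(y_i,y_j)$. These
products vanish on $L\otimes\CC^g$, and \eqref{trans} follows from \eqref{taylor}.

As a function of $v_{g+1}$, the matrix $(\ell_k,va_j)$ varies by a term of rank one.
Thus $D(va_1,\ldots,va_4)$ is a polynomial of degree at most $4$ in the linear forms
$(\ell_k,v_{g+1})$, and its homogeneous parts are harmonic. The theta series of the
parts of positive degree are elliptic cusp forms of level one and weight at most $8$,
so they vanish. The constant part gives \eqref{product}. \epf

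\begin{prop}\label{hyperdet}
For all $\tau\in\Hh_g$,
$$F_g(\tau;a_1,\ldots,a_4)=\frac{3\cdot2^{7-g}}{(2\pi)^{16}}
\sum_{\delta\ {\rm even}}\Det\bigl(R[\delta](a_i,a_j,a_k,a_l)\bigr)\ .$$
\end{prop}

\pf For $y=\sum_{r=1}^8\varepsilon_r\otimes y^r$, with $y^r\in\CC^g$, we have
$$\Theta(y)=2^{-g}\sum_\delta\prod_{r=1}^8\theta[\delta](y^r)\ .$$
Indeed, $\delta'$ decides which $v_i$ have half-integral coordinates, and the sum over
$\delta''$ imposes that each $v_i$ has even coordinate sum. Hence
$$\Theta\Bigl(\sum_k\ell_k\otimes z_k\Bigr)
=2^{-g}\sum_\delta\prod_{k=1}^4\theta[\delta](z_k)\,\theta[\delta](\ii z_k)\ .$$
The quartic part of $\theta[\delta](z)\theta[\delta](\ii z)$ is
$\frac1{12}R[\delta](z,z,z,z)$ if $\delta$ is even. It is zero if $\delta$ is odd,
because $\ii+\ii^3=0$. Taking the terms of degree $4$ in each $z_k$ gives
$$\sum_v\prod_{k=1}^4(\ell_k,vz_k)^4\,\qq(v)=\frac{2^{4-g}}{(2\pi)^{16}}
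\sum_{\delta\ {\rm even}}\prod_{k=1}^4R[\delta](z_k,z_k,z_k,z_k)\ .$$
Polarize in each $z_k$ and, given $s_1,\ldots,s_4\in S_4$, substitute
$a_{s_1(k)},\ldots,a_{s_4(k)}$ for the four copies of $z_k$. Then sum over the
permutations with the sign of $s_1s_2s_3s_4$. The left hand side becomes $F_g$, and
each product on the right becomes $24$ times the hyperdeterminant. \epf

\subsection{The leading term at a rational nodal curve}

Checking equations for $\J_g$ on degenerate curves is a classical method, used for
instance in \cite{vG,FGSM}. We work in the local coordinates
$$t_i:=e^{\pi\ii\tau_{ii}}\ ,\qquad w_{ij}:=e^{\pi\ii\tau_{ij}}\quad(i<j)\ ,$$
and put $q_{ij}:=w_{ij}^2$, so that
$\qq(v)=\prod_it_i^{(v_i,v_i)}\prod_{i<j}q_{ij}^{(v_i,v_j)}$. All our series converge
normally when the $w_{ij}$ stay in a compact subset of $\CC^*$ and $t$ is near $0$.
Consider the Laurent polynomial
$$\Phi(q_{12},\ldots,q_{34}):=\sum_{v_1,\ldots,v_4\ {\rm roots}}
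D(v_1,\ldots,v_4)\prod_{i<j}q_{ij}^{(v_i,v_j)}\ .$$
It is non-zero by Lemma \ref{lemD4}. Only linearly independent roots contribute, so all
its exponents lie in $\{-1,0,1\}$. For $I=\{1,2,k,l\}$, let $\Phi_{kl}$ be the same
polynomial in the variables $q_{ij}$, $i,j\in I$.

\begin{lem}\label{leading}
Each of $F_{kl}$ and $S_{kl}$ is the product of a nowhere vanishing function on $\Hh_g$
and a function of $(t,w)$ that is holomorphic near $t=0$ and equals $\Phi_{kl}$ at
$t=0$.
\end{lem}

\pf The series for $\gamma_j$ shows that
$\gamma_j=-2\pi e^{\pi\ii\tau_{jj}/4}\tilde\gamma_j$, where
$$\tilde\gamma_j=\sum_{n\in\ZZ^g}(-1)^{n_j}\bigl(n+\tfrac12e_j\bigr)\,
t_j^{n_j^2+n_j}\prod_{i\ne j}t_i^{n_i^2}\cdot m_n(w)\ .$$
Here $m_n$ is a Laurent monomial, equal to $1$ if $n\in\ZZ e_j$. So
$\tilde\gamma_j=e_j$ at $t=0$, and for $i\ne j$ the $i$-th coordinate of
$\tilde\gamma_j$ is divisible by $t_i$.

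Replace the $\gamma_j$ by the $\tilde\gamma_j$ in $S_{kl}$. This changes $S_{kl}$ by a
nowhere vanishing factor. Let $i\in I$. If $v_i\ne0$, then $\qq(v)$ is divisible by
$t_i^2$, and by $t_i^4$ unless $v_i$ is a root. If $v_i=0$, then the $i$-th row of the
determinant is divisible by $t_i$, so the term is divisible by $t_i^4$. Hence the series
is divisible by $\prod_{i\in I}t_i^2$. In the quotient, the only terms that survive at
$t=0$ have $v_i$ a root for $i\in I$ and $v_j=0$ for $j\notin I$. Their sum is
$\Phi_{kl}$.

Replacing the $\gamma_j$ by the $e_j$ gives $F_{kl}$, to which the same argument
applies. \epf

Take $2g$ distinct points $x_i,x_i'\in\CC$, and form the rational curve with $g$ nodes
in which $x_i$ is identified with $x_i'$. When the nodes are smoothed, the period
matrices of the nearby curves, suitably marked, satisfy
\begin{equation}\label{cross}
t_i\longrightarrow0\ ,\qquad q_{ij}\longrightarrow
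q_{ij}^\circ:=\frac{(x_i-x_j)(x_i'-x_j')}{(x_i-x_j')(x_i'-x_j)}
\end{equation}
(see \cite[Ch.~III]{Fay} or \cite[Ch.~IIIb, \S5]{Mumford}).

\begin{lem}\label{simple}
Suppose that $\Phi(q^\circ)=0$ for all choices of eight distinct points. Then
$\partial\Phi/\partial q_{34}$ does not vanish at $q^\circ$ for a general choice.
\end{lem}

\pf Give the three-dimensional space of polynomials of degree at most $2$ the
non-degenerate bilinear form $\{\ ,\ \}$ that polarizes the discriminant. The
polynomials
$$p_i(x):=\frac{(x-x_i)(x-x_i')}{x_i-x_i'}$$
are unit vectors, and a general quadruple of unit vectors has this form. A direct
computation gives
$$\{p_i,p_j\}=\frac{(x_i+x_i')(x_j+x_j')-2x_ix_i'-2x_jx_j'}{(x_i-x_i')(x_j-x_j')}
=\frac{1+q_{ij}^\circ}{1-q_{ij}^\circ}\ .$$
The five products other than $\{p_3,p_4\}$ can be given arbitrary general values. Fix a
general quadruple and substitute the five corresponding $q_{ij}^\circ$ in
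$q_{34}\Phi$. Since $\Phi\ne0$, the result is a non-zero polynomial in $q_{34}$, of
degree at most $2$, and $q_{34}^\circ$ is a root of it.

Now reflect $p_4$ in the plane spanned by $p_1$ and $p_2$. This is a birational
involution of the variety of quadruples of unit vectors. It preserves the five products,
and in general it changes $\{p_3,p_4\}$. So the polynomial has a second root different
from $q_{34}^\circ$, and both roots are simple. \epf

\subsection{Proofs of the main theorems}

\noindent{\it Proof of Theorem \ref{main}}

\vskip 6pt

\noindent Write each $a_j$ as a finite sum $\sum_nc_{jn}U_n$, and for $x\in\g$ set
$x^{(j)}:=\sum_nc_{jn}\,x(-n)$. The formula
$$\mu(x_1^4\otimes\cdots\otimes x_4^4):=
\bigl(x_1^{(1)}\bigr)^4\cdots\bigl(x_4^{(4)}\bigr)^4\,\mathbf1$$
defines a $\g$-equivariant linear map $\mu:\mathcal S\to\mathcal V$. By Proposition
\ref{invariant}, the linear form $\psi\circ\mu$ is $\g$-invariant. So $\psi(\mu(D))=0$
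by Proposition \ref{key}.

On the other hand, let $h_1,\ldots,h_4\in L$. Since $L$ is isotropic, \eqref{psi} gives
$$\psi\Bigl(\exp\Bigl(\sum_js_jh_j^{(j)}\Bigr)\mathbf1\Bigr)
=\Theta\Bigl(\sum_js_jh_j\otimes a_j\Bigr)\ .$$
Thus $\psi(\mu(h_1^4\otimes\cdots\otimes h_4^4))$ is the expression \eqref{taylor}. As
$D$ is a linear combination of such tensors,
$$(2\pi)^{16}F_g(\tau;a_1,\ldots,a_4)=\psi(\mu(D))=0\ .$$
The equivalence with \eqref{identity} is Proposition \ref{hyperdet}. \epf

\noindent{\it Proof of Theorem \ref{schottky}}

\vskip 6pt

\noindent{\it i.} The polynomials of type $\det^4$ in $a_1,\ldots,a_4$ form the
irreducible representation of ${\rm GL}_g$ attached to the partition $(4,4,4,4)$. So
\eqref{trans} says that $F_g$ is a modular form of the stated weight. It is non-zero by
Lemma \ref{leading}, since $\Phi\ne0$. Letting $\tau'\to\ii\infty$ in \eqref{product}
gives the assertion on the Siegel operator. For $g=4$, the form $F_4$ is scalar of weight
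$8$ and vanishes on $\J_4$. The Schottky--Igusa form generates the ideal of $\J_4$
\cite{Igusa,Freitag}. So the quotient of the two is a modular form of weight zero, that
is, a constant.

\vskip 3pt

\noindent{\it ii.} Let $\tilde F_{kl}(t,w)$ be the second factor of $F_{kl}$ in Lemma
\ref{leading}. By Theorem \ref{main} it vanishes at all period matrices. Passing to the
limit \eqref{cross} gives $\Phi_{kl}(q^\circ)=0$. So Lemma \ref{simple} applies, and for a
general rational nodal curve all the derivatives $\partial\Phi_{kl}/\partial q_{kl}$ are
non-zero at $q^\circ$.

Among the variables $w_{mn}$ with $3\le m<n\le g$, the polynomial $\Phi_{kl}$ involves
only $w_{kl}$. Hence the square matrix
$$\Bigl(\frac{\partial\tilde F_{kl}}{\partial w_{mn}}\Bigr)
_{3\le k<l\le g,\ 3\le m<n\le g}$$
is diagonal and invertible at the points with $t=0$ and $q=q^\circ$. By continuity it is
invertible at the period matrices of the smooth curves close to this nodal curve. At such
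a period matrix the $\tilde F_{kl}$ vanish, so the $dF_{kl}$ are non-zero multiples of the
$d\tilde F_{kl}$, and they are linearly independent. Since Teichm\"uller space is
connected, the independence holds outside a proper analytic subset of it.

Near a period matrix where the $dF_{kl}$ are independent, the equations $F_{kl}=0$ define
a reduced and smooth analytic space of dimension
$$\frac{g(g+1)}2-\frac{(g-2)(g-3)}2=3g-3\ .$$
It contains the germ of $\J_g$, which is an irreducible analytic subset of $\Hh_g$ of the
same dimension. Hence $\J_g$ is a generically reduced component of the locus $F_{kl}=0$.
The same holds for the zero locus of $F_g$, which lies between the two.

\vskip 3pt

\noindent{\it iii.} Differentiating \eqref{defF} term by term gives
$$\sum_{i\le j}\frac{\partial F_{kl}}{\partial\tau_{ij}}X_iX_j=\pi\ii\,Q_{kl}(X)\ .$$
By Rauch's variational formula, the pull-back of $d\tau_{ij}$ to Teichm\"uller space is a
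fixed non-zero multiple of the quadratic differential $\omega_i\omega_j$. Since $F_{kl}$
pulls back to zero, $Q_{kl}(\omega_1,\ldots,\omega_g)=0$. For a general marked curve the
$Q_{kl}$ are independent by {\it ii}. By Max Noether's theorem they are then a basis of
the quadrics containing the canonical curve. A general curve of genus $g\ge5$ is neither
trigonal nor a plane quintic, so they generate its ideal by Petri's theorem
\cite{ACGH}. \epf

\noindent{\it Proof of Theorem \ref{scalar}}

\vskip 6pt

\noindent Fix $\tau$, and let $\gamma$ denote the list of the $g-4$ gradients that occur
in $S_{kl}$. The alternating form $\det(u_1,\ldots,u_4,\gamma)$ in
$u_1,\ldots,u_4\in\CC^g$ is decomposable. So there are $a_1,\ldots,a_4\in\CC^g$ with
$$\det(u_1,\ldots,u_4,\gamma)=\det(\tp u_r\,a_s)_{1\le r,s\le4}\ .$$
Since $\tp{\ell_r(v)}\,a_s=(\ell_r,va_s)$, we obtain
$S_{kl}(\tau)=F_g(\tau;a_1,\ldots,a_4)$. By Theorem \ref{main}, $S_{kl}$ vanishes on
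$\J_g$.

For $M\in\Gamma_g(2)$, the theta transformation formula \cite{IgusaBook} gives
$$\gamma_j(M\tau)=\zeta_j(\det N)^{1/2}N\gamma_j(\tau)\ ,\qquad\zeta_j^4=1\ .$$
Hence, with $\zeta^4=1$,
$$\det(u_1,\ldots,u_4,\gamma(M\tau))
=\zeta\,(\det N)^{(g-2)/2}\det(\tp u_r\,\tp N^{-1}a_s)\ .$$
Together with \eqref{trans}, this yields
$S_{kl}(M\tau)=(\det N)^{2(g-2)+4}S_{kl}(\tau)$. So $S_{kl}$ has weight $2g$.

By Lemma \ref{leading}, $S_{kl}$ has the same leading term $\Phi_{kl}$ as $F_{kl}$. The
proof of Theorem \ref{schottky} {\it ii} therefore applies to the $S_{kl}$ without
change. \epf

\begin{remark}\label{remweak}
For $g\ge5$ the zero locus of $F_g$ is strictly larger than $\J_g$. Indeed $E_4$ vanishes
at $e^{2\pi\ii/3}$, so by \eqref{product} the zero locus contains
$\tau\oplus e^{2\pi\ii/3}$ for every $\tau\in\Hh_{g-1}$. We have not determined the other
components. Nor do we know whether the differential of $F_g$ gives all the quadrics at
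every non-hyperelliptic curve.
\end{remark}

\begin{remark}\label{remstable}
The non-existence statement of \cite{CSB} concerns scalar modular forms, and it is not
used here. Since a component of $F_{g+1}$ has a Fourier expansion of the usual kind, let us
say what becomes of the degeneration considered there. Glue two points $p,p'$ of a curve
$C$ of genus $g\ge4$ and smooth the node. The term of first order in the smoothing
parameter of $F_{g+1}(\tau;e_1,\ldots,e_4)$ is a sum of two parts. Up to constants, one is
the polar form of $Q_{34}$ at $(\omega(p),\omega(p'))$. The other is the first
Fourier--Jacobi coefficient at $\int_p^{p'}\omega$, divided by $E(p,p')^2$. Both are
bidifferentials in $(p,p')$, so rescaling the local coordinates does not separate them. By
Theorems \ref{main} and \ref{schottky}, for general $C,p,p'$ they are non-zero and cancel.
Thus the step of \cite{CSB} which infers that the two parts vanish separately does not hold
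for these functions.
\end{remark}

\end{document}
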